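# An elliptic integral solves Siegel's problem for G-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fresán, Lam and Qin proved that some $G$-functions of differential order 2 are not polynomials in algebraic pullbacks of hypergeometric series. We give a short proof from textbook facts, with the example $\int_0^z du/\sqrt{1+u+u^3}$. We show more: this function is transcendental over the field generated by all algebraic pullbacks of solutions of hypergeometric equations with complex parameters.

## 1. Introduction

### The problem and what was known

A *$G$-function* is a series $\sum c_nz^n\in\overline{\mathbb Q}[[z]]$ that satisfies a nonzero linear differential equation over $\overline{\mathbb Q}(z)$, and for which the conjugates of $c_n$ and the common denominator of $c_0,\dots,c_n$ grow at most exponentially. Its *differential order* is the least order of such a homogeneous equation.

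In analogy with Siegel's problem for $E$-functions, Fischler and Rivoal [FR] asked whether every $G$-function is a polynomial over $\overline{\mathbb Q}$ in functions
$$
\mu(z)\cdot{}_{p+1}F_p[a_1,\dots,a_{p+1};b_1,\dots,b_p\mid\lambda(z)].\tag{1}
$$
Here $p\ge0$, $a_i\in\mathbb Q$, $b_i\in\mathbb Q\setminus\mathbb Z_{\le0}$, the functions $\mu,\lambda$ are algebraic, and $\lambda$ is holomorphic at $0$ with $\lambda(0)=0$. They gave a negative answer assuming a period conjecture and a restriction on the $\lambda$'s.

Dreyfus and Rivoal [DR, Question 3] posed a broader question. It allows rational expressions, complex parameters, all solutions of the hypergeometric equations, and all $\lambda,\mu$ algebraic over $\mathbb C(z)$. They answered both questions negatively when the $\lambda$'s are rational functions of bounded degree. The original question was then settled by Fresán, Lam and Qin.

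**Theorem A** ([FLQ, Theorem 1.1.3]). *There exist $G$-functions of differential order 2 that are not polynomials over $\overline{\mathbb Q}$ in functions of the form (1).*

Theirs is the only proof I know of. It works in Tannakian categories and uses:

- the Lie algebra Goursat lemma of Fresán and Jossen [FJ];
- the Beukers–Heckman classification of hypergeometric differential Galois groups;
- rigidity, and the commensurability invariance of adjoint trace fields;
- a genus zero Shimura curve over a non-abelian cubic field, taken from Voight's tables;
- André's theorem that differential equations of geometric origin have $G$-function solutions.

### What is new

For $a_1,\dots,a_n,b_1,\dots,b_n\in\mathbb C$, the *hypergeometric equation* on $U=\mathbb P^1\setminus\{0,1,\infty\}$ is
$$
\prod_{i=1}^n(\theta+b_i-1)\,f=u\prod_{i=1}^n(\theta+a_i)\,f,\qquad \theta=u\frac d{du}.\tag{2}
$$
The series ${}_{p+1}F_p$ solves it with $n=p+1$ and $b_n=1$.

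A *hypergeometric pullback* on a small disc $\Delta\subset\mathbb C$ is a function $f\circ\lambda$, where $\lambda:\Delta\to U$ is holomorphic, nonconstant and algebraic over $\mathbb C(z)$, and $f$ is a nonzero local solution of some equation (2).

**Theorem B.** *Let $P\in\mathbb Q[z]$ be a cubic with distinct roots and $P(0)=1$. Assume that the $j$-invariant of the elliptic curve $E:y^2=P(z)$ is not an integer. Let*
$$
F(z)=\int_0^z\frac{du}{\sqrt{P(u)}}.
$$
*If $h_1,\dots,h_r$ $(r\geq 0)$ are hypergeometric pullbacks on a disc on which $F$ is holomorphic, then $F$ is transcendental over $\mathbb C(z,h_1,\dots,h_r)$.*

For example, $P=1+z+z^3$ has $j(E)=6912/31$, and then
$$
F=z-\tfrac14z^2+\tfrac18z^3-\tfrac{13}{64}z^4+\cdots.
$$

Theorem B gives a negative answer to the unrestricted question of Dreyfus and Rivoal, which to my knowledge is new. It also gives Theorem A at once.

**Proof that Theorem B implies Theorem A.** The series $F$ has rational coefficients and a positive radius of convergence, and it satisfies $2PF''+P'F'=0$. Choose an integer $D\ge1$ with $DP\in\mathbb Z[z]$. Since
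$$
F'=\sum_{m\ge0}\binom{2m}{m}\Bigl(\frac{1-P}4\Bigr)^m,
$$
the coefficients of $F$ up to $z^n$ have the common denominator $(4D)^n\operatorname{lcm}(1,\dots,n)$. This grows at most exponentially by Chebyshev's estimate, so $F$ is a $G$-function.

If $F$ had order 1, it would be a rational multiple of $F'$, hence algebraic. This contradicts the case $r=0$ of Theorem B, so the order is 2.

Finally, on a suitable small disc near $0$, each function (1) is either algebraic or an algebraic function times a hypergeometric pullback. A polynomial in such functions is therefore algebraic over some field $\mathbb C(z,h_1,\dots,h_r)$, and cannot equal $F$. ∎

The proof of Theorem B compares monodromy groups modulo a prime $\ell$. Up to conjugation, the absolute Galois group of a solvable extension of $\mathbb Q$ acts trivially on hypergeometric monodromy (Lemma 1). On the periods of $F$ modulo $\ell$ it acts through all of $\mathrm{SL}_2(\mathbb F_\ell)$ (Lemma 2). The two monodromies are therefore independent modulo $\ell$ (Proposition 3), which rules out an algebraic relation.

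Of the ingredients of [FLQ] listed above, only the idea of rigidity remains, and we prove the form we need by a matrix computation. The argument treats reducible, imprimitive and primitive hypergeometric equations alike.

## 2. Four standard facts

We compose loops so that analytic continuation is a left action. For any base point, the topological fundamental group of $U$ is freely generated by simple loops $g_0,g_1$ around $0,1$, chosen so that $(g_0g_1)^{-1}$ is a simple loop around $\infty$. Call a linear representation $\rho$ of this group *special* if
$$
\operatorname{rank}(\rho(g_1)-1)\le1 .
$$

**(F1) Local monodromy** (Pochhammer; see [BH, §2]). *The monodromy representation of (2) is special.*

Indeed, for generic parameters there are $n-1$ independent solutions holomorphic at $1$, and the rank bound extends to all parameters by continuity. This is the only property of the equation (2) on $U$ that we use.

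**(F2) The arithmetic fundamental group** ([SGA1, IX.6.1 and XII.5.2]). *Let $Y$ be a smooth geometrically connected curve over a field $K\subset\mathbb C$, with a base point in $Y(\mathbb C)$. Let $\widehat\pi(Y)$ be the profinite completion of the topological group $\pi_1(Y(\mathbb C))$. The étale fundamental group $\Pi(Y_K)$ fits into an exact sequence of profinite groups*
$$
1\to\widehat\pi(Y)\to\Pi(Y_K)\to\operatorname{Gal}(\overline K/K)\to1,
$$
*functorial in the pointed curve and in $K$. If $Y$ is an elliptic curve with period lattice $\Lambda=\pi_1(Y(\mathbb C))$, the conjugation action on $\Lambda/\ell\Lambda\cong Y[\ell]$ is the usual Galois action on the $\ell$-torsion points.*

**(F3) The branch cycle lemma** ([MM, Chapter I, §2]). *If $K\subset\overline{\mathbb Q}$ contains all roots of unity, then conjugation by any element of $\Pi(U_K)$ preserves the $\widehat\pi(U)$-conjugacy class of each of $g_0$, $g_1$ and $g_0g_1$.*

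**(F4) Inertia and Frobenius** ([Si2, Proposition V.6.1]; [Si1, Chapters V and VII]). *Let $E/\mathbb Q$ be an elliptic curve with $j(E)\notin\mathbb Z$.*

- *For all but finitely many primes $\ell$, some element of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on $E[\ell]$ as a transvection, that is, as $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ in some basis.* (This comes from the Tate curve.)
- *If $p$ is a prime of good reduction, there is an integer $a$ with $a^2<4p$ such that a Frobenius element at $p$ has characteristic polynomial $T^2-aT+p$ on $E[\ell]$ for every prime $\ell\ne p$.*

**Notation.** Homomorphisms from $\pi_1(Y(\mathbb C))$ to finite groups are extended continuously to $\widehat\pi(Y)$. The group $\Pi(Y_K)$ acts on them on the right by
$$
\rho^s(\gamma)=\rho(s\gamma s^{-1}).
$$
Let $\mathbb Q^{\rm ab}$ be the maximal abelian extension of $\mathbb Q$, and let $S$ be the maximal abelian extension of $\mathbb Q^{\rm ab}$. From now on $E$ is the curve of Theorem B. We identify $\pi_1(E(\mathbb C))$ with the lattice $\Lambda\subset\mathbb C$ of periods of $dz/y$.

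## 3. The two Galois actions

The first lemma is a variant of the rigidity arguments of Levelt (see [BH, Theorem 3.5]) and Belyi [Be]. It needs no irreducibility hypothesis.

**Lemma 1.** *Let $k$ be a finite field, and let $\rho:\widehat\pi(U)\to\mathrm{GL}_n(k)$ be special, with image $G$. For every $s\in\Pi(U_S)$, the representation $\rho^s$ is conjugate to $\rho$ by an element of $G$.*

**Proof.** Let $C$ be the centralizer of $g_0$ in $\Pi(U_{\mathbb Q^{\rm ab}})$. By (F3), $C$ surjects onto $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q^{\rm ab})$. It suffices to prove
$$
\rho^{st}=\rho^{ts}\qquad(s,t\in C).\tag{3}
$$
Indeed, the stabilizer of $\rho$ in $\Pi(U_{\mathbb Q^{\rm ab}})$ is then a closed subgroup containing all commutators of $C$. Its image in the Galois group therefore contains $\operatorname{Gal}(\overline{\mathbb Q}/S)$. So every element of $\Pi(U_S)$ is an element of $\widehat\pi(U)$ times an element fixing $\rho$, which gives the lemma.

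To prove (3), write
$$
A=\rho(g_0),\qquad B=\rho(g_1)=1+v\varphi,
$$
where $v$ is a column vector and $\varphi$ is a row vector. The space $k[A]v$ is stable under left multiplication by $A$ and $B$, hence by the finite group $G$. Likewise $\varphi\,k[A]$ is stable under right multiplication by $G$.

Let $s\in C$. Then $\rho^s(g_0)=A$, and by (F3) there is $g\in G$ with $\rho^s(g_1)=gBg^{-1}=1+(gv)(\varphi g^{-1})$. Therefore
$$
\rho^s(g_1)=1+\alpha_s\,v\varphi\,\beta_s\qquad\text{for some }\alpha_s,\beta_s\in k[A].\tag{4}
$$

The determinant formula for a rank one perturbation gives, in $k[[T]]$,
$$
\det\bigl(1-TA(1+v\varphi)\bigr)=\det(1-TA)\Bigl(1-\sum_{m\ge1}(\varphi A^mv)\,T^m\Bigr).
$$
By (F3), $\rho^s(g_0g_1)$ is conjugate to $\rho(g_0g_1)$. So the left side is unchanged when $(v,\varphi)$ is replaced by $(\alpha_sv,\varphi\beta_s)$. The powers $A^m$ with $m\ge1$ span $k[A]$, since $A$ has finite order. Hence
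$$
\varphi\,\beta_s\,\xi\,\alpha_s\,v=\varphi\,\xi\,v\qquad\text{for all }\xi\in k[A].\tag{5}
$$

Let $J$ be the linear span of the matrices $\xi v\varphi\eta$ with $\xi,\eta\in k[A]$. It is closed under multiplication. By (5) and the commutativity of $k[A]$,
$$
(\alpha_sM\beta_s)(\alpha_sN\beta_s)=\alpha_sMN\beta_s\qquad(M,N\in J).
$$
It follows that the set of $\gamma\in\widehat\pi(U)$ satisfying
$$
\rho(\gamma)-1\in J\quad\text{and}\quad\rho^s(\gamma)-1=\alpha_s\bigl(\rho(\gamma)-1\bigr)\beta_s\tag{6}
$$
is closed under products. Condition (6) depends only on the element $(\rho(\gamma),\rho^s(\gamma))$ of the finite group $G\times G$, so this set is a closed subgroup. By (4) it contains all $g_0^mg_1g_0^{-m}$ with $m\in\mathbb Z$. The closed subgroup generated by these elements is normal, so (6) holds for every conjugate of $g_1$ in $\widehat\pi(U)$.

By (F3) we may therefore apply (6) to $\gamma=tg_1t^{-1}$, where $t\in C$. Using (4) for $t$, we get
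$$
\rho^{st}(g_1)=\rho^s(tg_1t^{-1})=1+\alpha_s\alpha_t\,v\varphi\,\beta_t\beta_s .
$$
This is symmetric in $s$ and $t$. Since also $\rho^{st}(g_0)=A=\rho^{ts}(g_0)$, we obtain (3). ∎

The second lemma is a well-known argument of Serre (compare [Se]).

**Lemma 2.** *For infinitely many primes $\ell\ge5$, every subgroup of $\operatorname{Gal}(\overline{\mathbb Q}/S)$ of index less than $\ell$ contains an element acting as $-1$ on $E[\ell]$.*

**Proof.** Fix $p$ and $a$ as in (F4). The negative integer $a^2-4p$ is a nonsquare modulo infinitely many primes $\ell$. For such $\ell\neq p$, Frobenius at $p$ stabilizes no line of $E[\ell]$.

If $\ell$ is also large, the image of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ contains a transvection. Its conjugate by Frobenius is a transvection with a different fixed line. In a basis along these two lines, the two transvections are upper and lower elementary matrices, so they generate $\mathrm{SL}_2(\mathbb F_\ell)$.

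This group is perfect for $\ell\ge5$. The image of $\operatorname{Gal}(\overline{\mathbb Q}/S)$ is the second derived subgroup of the image of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, so it equals $\mathrm{SL}_2(\mathbb F_\ell)$. Finally, a subgroup of $\mathrm{SL}_2(\mathbb F_\ell)$ of index less than $\ell$ contains every element of order $\ell$, and so is the whole group. ∎

For $P=1+z+z^3$ one can take $p=3$ and $a=0$, so all large primes $\ell\equiv2\pmod3$ work.

## 4. Independence modulo $\ell$

Taking commutators with an element that acts as $-1$, as we do next, is a familiar device in Kummer theory (Sah's lemma).

**Proposition 3.** *Let $X$ be a smooth connected complex algebraic curve, let $x\in X$, and put $\Gamma=\pi_1(X,x)$. Let $\varepsilon:X\to E$ and $\lambda_1,\dots,\lambda_r:X\to U$ be nonconstant morphisms. Then infinitely many primes $\ell$ have the following property.*

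*For all special representations $\rho_i$ of $\pi_1(U,\lambda_i(x))$ over a finite field $(1\le i\le r)$, and every $w\in\Lambda$, there is $\gamma\in\Gamma$ with*
$$
\rho_i(\lambda_{i*}\gamma)=1\ \text{ for all } i,\qquad \varepsilon_*\gamma\equiv w\pmod{\ell\Lambda}.
$$

**Proof.** The curve and the morphisms are defined over a field $K\subset\mathbb C$ finitely generated over $S$. The image of $\Pi(X_K)$ in $\operatorname{Gal}(\overline{\mathbb Q}/S)$ has finite index $d_0=[K\cap\overline{\mathbb Q}:S]$.

A nonconstant morphism of curves is a finite covering over the complement of a finite set. So $\lambda_{i*}\Gamma$ has finite index $d_i$ in $\pi_1(U,\lambda_i(x))$, and $\varepsilon_*\Gamma$ has finite index $e$ in $\Lambda$. Take any $\ell$ from Lemma 2 with
$$
\ell>\max(e,\ d_0d_1\cdots d_r).
$$
The map $\kappa:\widehat\Gamma\to\Lambda/\ell\Lambda$ induced by $\varepsilon$ is then surjective.

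Let $G_i$ be the image of $\rho_i$, and put $\psi_i=\rho_i\circ\lambda_{i*}:\widehat\Gamma\to G_i$. By Lemma 1 and functoriality, $\psi_i^s$ is $G_i$-conjugate to $\psi_i$ for every $s\in\Pi(X_K)$. Thus $\Pi(X_K)$ normalizes $\ker\psi_i$ and acts on the set of $G_i$-conjugates of $\psi_i$.

The normal subgroup $\widehat\Gamma$ has at most $[G_i:\psi_i(\widehat\Gamma)]\le d_i$ orbits on this set, and $\Pi(X_K)$ permutes these orbits. So the elements that preserve the $\widehat\Gamma$-orbit of every $\psi_i$ form a subgroup of index at most $d_1\cdots d_r$. Its image in $\operatorname{Gal}(\overline{\mathbb Q}/S)$ has index less than $\ell$. By Lemma 2, this subgroup contains an element $s$ acting as $-1$ on $E[\ell]$.

For each $i$ we can now choose $s_i\in s\widehat\Gamma$ with $\psi_i^{s_i}=\psi_i$. By (F2) we also have $\kappa^{s_i}=-\kappa$. Define maps of sets
$$
c_i:\widehat\Gamma\to\widehat\Gamma,\qquad c_i(\gamma)=\gamma\,s_i\gamma^{-1}s_i^{-1}.
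$$
They satisfy
$$
\psi_i(c_i(\gamma))=1,\qquad c_i(\ker\psi_m)\subset\ker\psi_m\ \text{ for all }m,\qquad \kappa(c_i(\gamma))=2\kappa(\gamma).
$$
Hence $c_r\circ\dots\circ c_1$ maps $\widehat\Gamma$ into $\bigcap_i\ker\psi_i$ and multiplies $\kappa$ by $2^r$. Since $\ell$ is odd, $\kappa$ maps $\bigcap_i\ker\psi_i$ onto $\Lambda/\ell\Lambda$.

This gives an element of $\widehat\Gamma$ with the required properties. It can be taken in $\Gamma$, because $\Gamma$ and $\widehat\Gamma$ have the same image in the finite group $G_1\times\dots\times G_r\times\Lambda/\ell\Lambda$. ∎

## 5. Proof of Theorem B

Write $h_i=f_i\circ\lambda_i$ on the disc $\Delta$, and put $h=(h_1,\dots,h_r)$. Let $X$ be a smooth connected curve with function field $\mathbb C(z,\sqrt P,\lambda_1,\dots,\lambda_r)$. After removing finitely many points of $X$, the function $z$ is regular and we have nonconstant morphisms
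$$
\varepsilon=(z,\sqrt P):X\to E,\qquad\lambda_i:X\to U.
$$
After shrinking $\Delta$, the given branches identify it with an open subset of $X$.

Suppose that $F$ is algebraic over $\mathbb C(z,h)$. Then there is a polynomial $\Phi$ with complex coefficients such that
$$
\Phi\bigl(z,h(z),F(z)\bigr)=0\quad\text{on }\Delta,\tag{7}
$$
and such that $\Phi(x,h(x),Y)$ is a nonzero polynomial in $Y$ for some point $x\in\Delta$. Since $\Lambda$ is infinite, we can choose $w\in\Lambda$ with
$$
\delta:=\Phi\bigl(x,h(x),F(x)+w\bigr)\ne0 .
$$

Extend each $f_i$ to a basis $f_{i,1}=f_i,f_{i,2},\dots,f_{i,n_i}$ of solutions of its hypergeometric equation near $\lambda_i(x)$. Let $M_i$ be the monodromy representation in this basis. Continue (7) analytically along a loop $\gamma\in\pi_1(X,x)$ and evaluate at $x$. Since $F$ changes by the period $\varepsilon_*\gamma$, we get
$$
\Phi\bigl(x,(\gamma h)(x),F(x)+\varepsilon_*\gamma\bigr)=0,
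\qquad
(\gamma h_i)(x)=\sum_m M_i(\lambda_{i*}\gamma)_{m,1}\,f_{i,m}(\lambda_i(x)).\tag{8}
$$

Let $R\subset\mathbb C$ be the subring generated by the following finitely many numbers:

- $x$, $F(x)$, $1/\delta$, a basis of $\Lambda$, and the coefficients of $\Phi$;
- the values $f_{i,m}(\lambda_i(x))$;
- the entries of $M_i(g_0)^{\pm1}$ and $M_i(g_1)^{\pm1}$.

By the Nullstellensatz, $R\otimes\mathbb Q$ has a ring homomorphism to a number field $L$. It sends $R$ into $\mathcal O_L[1/N]$ for some integer $N\geq1$. So for every prime $\ell\nmid N$ there is a ring homomorphism $R\to k$ to a finite field of characteristic $\ell$. Choose such an $\ell$ among the primes of Proposition 3.

The reductions $\rho_i$ of the $M_i$ are special by (F1), since the vanishing of $2\times2$ minors is preserved. Let $\gamma$ be the loop that Proposition 3 gives for these $\rho_i$ and for $w$.

Each $M_i(\lambda_{i*}\gamma)$ reduces to the identity, so $(\gamma h_i)(x)$ and $h_i(x)$ have the same image in $k$. So do $\varepsilon_*\gamma$ and $w$, since their difference lies in $\ell\Lambda\subset\ell R$. By (8), the image of $\delta$ in $k$ is zero. But $\delta$ is a unit of $R$. This contradiction proves Theorem B, and with it Theorem A. ∎

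## 6. Remarks

1. **Some hypothesis on $E$ is needed.** For $P=1+z^3$ the curve has complex multiplication, and $F=z\cdot{}_2F_1[\frac13,\frac12;\frac43\mid-z^3]$. We used $j(E)\notin\mathbb Z$ only in Lemma 2. Serre [Se] proved that the Galois image in $\mathrm{GL}(E[\ell])$ is the whole group for all large $\ell$ whenever $E/\mathbb Q$ has no complex multiplication. With that deeper input, Theorem B holds for all such curves.

2. **There are infinitely many inequivalent examples.** For $P=1+mz+z^3$ we have $j(E)=1728-46656/(4m^3+27)$. For integers $m\ge23$ these values are distinct and lie strictly between $1727$ and $1728$. The equation $2PF''+P'F'=0$ has non-scalar local monodromy exactly at the roots of $P$ and at $\infty$, and these four points determine $j(E)$. So the resulting local systems are pairwise inequivalent under automorphisms of $\mathbb P^1$ and rank one twists.

3. **Scope.** Our second order equations are reducible, which Theorem A allows. The separate results of [FLQ] on irreducible counterexamples to Dwork's conjecture are not reproved here.
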